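\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{fact}[lem]{Fact}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\M{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\h{\mathfrak{h}}
\def\HD{\mathrm{dim_H}}
\def\BD{\mathrm{dim_B}}
\def\UBD{\overline{\mathrm{dim}}_{\mathrm{B}}}
\def\diam{\mathrm{diam}\,}
\def\vol{\mathrm{vol}}
\def\eps{\epsilon}

\title{Hausdorff dimension of complex H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The attractor $J^-$ of a dissipative complex H\'enon map consists of the points with bounded backward orbit. We prove that its Hausdorff and box dimensions are both equal to $2+\max h_\mu/|\lambda^-_\mu|$, the maximum being over ergodic measures, and that this number depends continuously on the map. No hyperbolicity is assumed and no parameter is excluded. For the maps $(x^2+a+y,bx)$ we find two terms of the asymptotics as $b\to0$. The second term is given by the Green function of the Mandelbrot set. At $(a,b)=(-2,0)$ this answers, for the complex attractor, a question of J.-C.\ Yoccoz.
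\end{abstract}

\section{Introduction}

\paragraph{H\'enon attractors.}
Let
$$T_{a,b}(x,y)=(x^2+a+y,\,bx).$$
J.-C.\ Yoccoz asked about the Hausdorff dimension of the real attractor of $T_{a,b}$ when $(a,b)$ approaches $(-2,0)$ within a large set of parameters. Does it converge to the dimension of the limiting curve, and at what speed? N.\ Dobbs, J.\ Graczyk and N.\ Mihalache~\cite{DGM} carried the question over to holomorphic dynamics by putting $b=0$ and replacing the attractor with the Julia set $J_c$ of $z^2+c$. They showed that
$$C^{-1}\sqrt{c+2}\;\leq\;\HD(J_c)-1\;\leq\; C\,|\log(c+2)|\sqrt{c+2}$$
on a set of real Collet-Eckmann parameters with full one-sided density at $-2$. In~\cite{DGM2} they found the best constant in the lower bound. The upper bound cannot hold without a selection of parameters, because $\HD(J_c)$ is discontinuous at $-2$.

The question has a second holomorphic version, which keeps both the Jacobian and the attractor. For complex $a,b$ with $0<|b|<1$, the closure in $\C^2$ of the unstable manifold of any saddle point is one and the same set $J^-$, see~\cite{BS2}. At $b=0$ it collapses onto a complex line. We compute its dimension for all parameters.

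\paragraph{Main result.}
By a \emph{H\'enon map} we mean a finite composition $f$ of maps of $\C^2$ of the form $(x,y)\mapsto(p_j(x)+y,\,b_jx)$, where $b_j\neq0$ and $p_j$ is a polynomial of degree $d_j\geq2$. Every polynomial automorphism of $\C^2$ with positive entropy is conjugate to one of these~\cite{FM}. We fix the degrees $d_j$, put $d=\prod d_j$, and write $\cH$ for the resulting space of maps, with the topology given by the coefficients. The map $f$ is \emph{dissipative} if the constant $\beta=|\det Df|$ is less than $1$.

Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit respectively, and let $J^\pm=\partial K^\pm$. If $f$ is dissipative then $J^-=K^-$. This set is unbounded, and by its box dimension $\BD(J^-)$ we mean that of its intersection with any sufficiently large bidisk.

An ergodic measure $\mu$ with entropy $h_\mu>0$ has Lyapunov exponents $\lambda^-_\mu<0<\lambda^+_\mu$. Define
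\begin{equation}\label{equ:t}
t(f):=\sup\left\{\frac{h_\mu}{|\lambda^-_\mu|}\;:\;\mu\text{ ergodic},\ h_\mu>0\right\}.
\end{equation}

\begin{theo}\label{theo:main}
For every dissipative H\'enon map $f$,
$$\HD(J^-)=\BD(J^-)=2+t(f),$$
and the supremum in \eqref{equ:t} is attained. The function $f\mapsto\HD(J^-)$ is continuous on the set of all dissipative maps in $\cH$.
\end{theo}

Equivalently, $\HD(J^-)-2$ is the zero of the pressure $t\mapsto\sup_\mu(h_\mu+t\lambda_\mu^-)$, with $\mu$ as in \eqref{equ:t}. Bowen's formula therefore survives homoclinic tangencies, indifferent cycles and infinitely many sinks.

Let $G_\M$ be the Green function of the Mandelbrot set $\M$, that is, $G_\M(a)=\lim 2^{-n}\log^+|p_a^n(a)|$ with $p_a(x)=x^2+a$. It vanishes exactly on $\M$.

\begin{theo}\label{theo:asym}
Let $a_0\in\C$. As $(a,b)\to(a_0,0)$ in $\C\times(\C\setminus\{0\})$, the attractor $J^-_{a,b}$ of $T_{a,b}$ satisfies
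$$\HD(J^-_{a,b})=2+\frac{\log2}{\log(2/|b|)+\frac12G_\M(a_0)+o(1)}\,.$$
In particular, along every approach to $(-2,0)$,
$$\HD(J^-_{a,b})=2+\frac{\log 2}{\log(2/|b|)+o(1)}\,.$$
\end{theo}

These theorems concern the attractor in $\C^2$. We do not treat the real attractor of Yoccoz' original formulation. Nor do we decide the question, recalled in~\cite{DGM}, of whether $\HD(J_c)$ stays away from $2$ for real $c$.

\subsection{Hyperbolic and non-hyperbolic parameters}

\paragraph{Hyperbolic maps.}
When $f$ is uniformly hyperbolic, the formula of Theorem~\ref{theo:main} is due to A.\ Verjovsky and H.\ Wu~\cite{VW} and to C.\ Wolf~\cite{W1}. The dimension is then a real analytic function of $f$. The model for these results is the theorem of H.\ McCluskey and A.\ Manning on horseshoes~\cite{MM}.

\paragraph{General H\'enon maps.}
Outside the hyperbolic locus we know only of estimates. J.\ E.\ Forn\ae ss and N.\ Sibony~\cite{FS} deduced $\HD(J^-)>2$ from the H\"older continuity of the Green function. For dissipative maps, Wolf~\cite{W2} bounded the upper box dimension away from $4$ in terms of the Jacobian and the growth of the derivative.

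Theorem~\ref{theo:main} gives a bound in terms of the degree and the Jacobian alone. We have $h_\mu\leq\log d$ and $|\lambda_\mu^-|=|\log\beta|+\lambda^+_\mu\geq|\log\beta|+h_\mu/2$, so
$$\BD(J^-)\leq2+\frac{2\log d}{2|\log\beta|+\log d}\,.$$
For example, $\BD(J^-)<3$ whenever $\beta<d^{-1/2}$.

\paragraph{Comparison with the logistic family.}
In one variable both the formula and the continuity fail. There are quadratic Julia sets whose Hausdorff dimension exceeds that of all their hyperbolic subsets by a definite amount~\cite{AL}. By M.\ Shishikura's theorem~\cite{Sh}, $\HD(J_c)$ is discontinuous at each $c\in\partial\M$ where it is less than $2$. Positive results, such as those of F.\ Przytycki~\cite{Pr2} and of J.\ Graczyk and S.\ Smirnov~\cite{GS}, need a Collet-Eckmann or summability condition.

\subsection{Methods and statement of the results}

\paragraph{Dissipation as a Collet-Eckmann condition.}
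For a Collet-Eckmann polynomial, a disk of radius $r$ centred on the Julia set reaches the large scale within $O(\log 1/r)$ iterates. For the inverse of a dissipative H\'enon map, the same is true of every ball, simply because volume grows exponentially. This is all that we use about dissipation.

Write $B_R=\{|x|\leq R,\ |y|\leq R\}$ and let $R$ be as in Fact~\ref{fa:filt} below. We say that $f$ has \emph{exponential escape}, with constants $R$, $C$ and $\kappa>0$, if
\begin{equation}\label{equ:esc}
\vol\Big(\bigcap_{j=0}^nf^j(B_{R+1})\Big)\leq Ce^{-\kappa n}\qquad\text{for all }n\geq0.
\end{equation}

\begin{theo}\label{theo:esc}
Let $f$ be a H\'enon map, of any Jacobian, with exponential escape. Then $\HD(J^-)=\BD(J^-)=2+t(f)$ and the supremum in \eqref{equ:t} is attained. The dimension is continuous on each subset of $\cH$ on which the constants $R,C,\kappa$ can be kept fixed.
\end{theo}

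The inverse of a H\'enon map is conjugate to a H\'enon map, so there is a corresponding statement for $J^+$.

\paragraph{Upper estimate.}
We pick a point at random from a fine net of $J^-$ and zoom in on it through dyadic cubes. Each cube is iterated until it reaches the large scale, which produces a sequence of bounded holomorphic maps. Averaging over scales and applying Montel's theorem, we obtain a stationary process of holomorphic maps, which we call a \emph{scenery}. Its entropy per scale is at least the upper box dimension. A scenery gives rise to an invariant measure, and the mean number of iterates per scale determines one of its Lyapunov exponents. The decisive estimate is Proposition~\ref{prop:entropy}, which compares the two entropies. The same argument applies to a convergent sequence of maps, and this is the source of continuity.

Turning box dimension into the entropy of a stationary process of magnifications is H.\ Furstenberg's method of CP-chains~\cite{Fu}, see also~\cite{HS}. Sceneries of hyperbolic Julia sets were studied in~\cite{BFU}. Rescaled families of holomorphic parametrizations were used for H\'enon maps by E.\ Bedford and J.\ Smillie~\cite{BS8}. For smooth surface diffeomorphisms, the principle that entropy is produced only at passages to the large scale appears in~\cite{BCS,Bu}, where it rests on Yomdin's theory.

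\paragraph{Lower estimate.}
This half is standard. It combines A.\ Katok's horseshoes with the holomorphic motion formed by their unstable manifolds.

\paragraph{Degeneration.}
Theorem~\ref{theo:asym} needs the limit of $\lambda^+_\mu$, as $b\to0$, for measures whose entropy tends to $\log2$. For the measure of maximal entropy this limit was found by R.\ Dujardin~\cite{Du}. Results of a similar kind, for sequences converging to a diffeomorphism, are in~\cite{BCS,BLT}. Our limit map is not invertible, and we obtain the statement from one-dimensional sceneries.

\subsection{Structure of the paper}
Section~\ref{sec:facts} collects the results that we quote. Sceneries are constructed and studied in Section~\ref{sec:stat}. Section~\ref{sec:up} contains the upper bound. Section~\ref{sec:low} contains the lower bound and the proofs of Theorems~\ref{theo:main} and~\ref{theo:esc}. Theorem~\ref{theo:asym} is proved in Section~\ref{sec:asym}.

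\section{H\'enon maps and their invariant measures}\label{sec:facts}

The first fact comes from the usual filtration of $\C^2$, see~\cite{FM,BS1}.

\begin{fact}\label{fa:filt}
Let $f\in\cH$. For all $R\geq1$ large enough, locally uniformly in $f$, the set $X=K^-\cap B_R$ is compact, contains $K^+\cap K^-$ and satisfies $f^{-1}(X)\subset X$. Each bounded subset of $K^-$ lies in $f^n(X)$ for some $n\geq0$.
\end{fact}

Hence $\HD(K^-)=\HD(X)$, and the upper and lower box dimensions of $X$ do not depend on $R$. By Poincar\'e recurrence, all invariant probability measures live on $K^+\cap K^-$.

\begin{fact}[\cite{BLS}]\label{fa:mme}
Every invariant probability measure of $f$ has entropy at most $\log d$, and there is an ergodic one with entropy $\log d$.
\end{fact}

An ergodic measure has two Lyapunov exponents $\lambda^-_\mu\leq\lambda^+_\mu$, each of real multiplicity two, and $\lambda^-_\mu+\lambda^+_\mu=\log\beta$. The next fact combines Ruelle's inequality~\cite{Ru} with the Ledrappier-Young formula~\cite{LY}. See \cite[Section~2]{BLS} for Pesin theory in this setting.

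\begin{fact}\label{fa:ly}
Let $\mu$ be ergodic with $h_\mu>0$. Then $\lambda_\mu^+\geq h_\mu/2$ and $\lambda_\mu^-\leq-h_\mu/2$. Almost every point has stable and unstable manifolds, which are holomorphic curves. The conditional measures of $\mu$ on them have, almost everywhere, pointwise dimension $h_\mu/|\lambda_\mu^-|$ and $h_\mu/\lambda^+_\mu$ respectively.
\end{fact}

A \emph{horseshoe} is a transitive, locally maximal, hyperbolic Cantor set. We use Katok's theorem~\cite{Ka} in the form given in \cite[Theorem~3.3]{ACW}.

\begin{fact}\label{fa:katok}
Let $\mu$ be ergodic with $h_\mu>0$ and let $\eps>0$. There are a horseshoe $\Lambda$ in the $\eps$-neighbourhood of the support of $\mu$ and an integer $n\geq1$ such that $h_{\rm top}(f|_\Lambda)>h_\mu-\eps$ and $\|Df^nv\|\geq e^{n(\lambda_\mu^--\eps)}$ for every unit vector $v$ in the stable bundle of $\Lambda$.
\end{fact}

The results of \cite{Ru,LY,ACW} are stated on compact manifolds. They apply here because the restriction of $f$ to a large ball extends to a diffeomorphism of $S^4$.

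\paragraph{Notation.}
$H(U\mid V)$ is the Shannon entropy of a discrete random variable $U$ conditioned on a random variable or $\sigma$-algebra $V$. For a sequence $(\xi_j)$ we write $\xi_{[p,q]}=(\xi_p,\dots,\xi_q)$.

\section{Statistical methods}\label{sec:stat}

In this section $g:\C^2\to\C^2$ is any holomorphic map, invertible or not.

\subsection{Passages to the large scale}

Let $k\in\{1,2\}$. In $\C^k=\R^{2k}$ consider
$$Q=[0,1]^{2k},\qquad\Omega=(-1,2)^{2k},\qquad\cD=\{0,1\}^{2k}.$$
For a \emph{digit} $\xi\in\cD$ put $S_\xi(\zeta)=(\zeta+\xi)/2$. This map is holomorphic, and $S_\xi(\Omega)$ is compactly contained in $\Omega$. We fix a Borel choice of binary expansion $\zeta=\sum_{j\geq1}2^{-j}\xi_j$ for the points of $Q$.

Given a holomorphic map $\Phi:\Omega\to\C^2$ and a point $\zeta\in Q$, define for $j\geq0$
\begin{equation}\label{equ:n}
\Phi_j=\Phi\circ S_{\xi_1}\circ\dots\circ S_{\xi_j},\qquad
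n_j=\min\{n\geq0:\diam g^n(\Phi_j(\Omega))\geq1\}.
\end{equation}
Both depend only on $\xi_{[1,j]}$. The sets $\Phi_j(\Omega)$ decrease and contain $\Phi(\zeta)$, so the sequence $n_j$ is non-decreasing.

\subsection{Sceneries}

For a closed ball $Y\subset\C^2$, let $\mathcal O(Y)$ be the space of holomorphic maps $\Omega\to Y$. With locally uniform convergence it is compact and metrizable.

\begin{defi}
A $k$-dimensional \emph{scenery} for $g$ is a stationary process $\omega_j=(\phi_j,\xi_j,\tau_j)$, $j\in\Z$, with values in $\mathcal O(Y)\times\cD\times\Z_{\geq0}$ for some $Y$, which has the following properties. Put
$$\zeta_j=\sum_{l\geq1}2^{-l}\xi_{j+l},\qquad z_j=\phi_j(\zeta_j).$$
Then $\bar\tau:=\E\,\tau_0<\infty$ and, almost surely,
\begin{enumerate}
\item[\rm(S1)] $\phi_j=g^{\tau_j}\circ\phi_{j-1}\circ S_{\xi_j}$ for all $j$;
\item[\rm(S2)] $\phi_0$ is not constant;
\item[\rm(S3)] $g^n(z_0)\in Y$ for all $n\geq0$.
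\end{enumerate}
Let $\cF_j$ be the $\sigma$-algebra generated by $(\omega_l)_{l\leq j}$. The \emph{entropy} of the scenery is $\h:=H(\xi_1\mid\cF_0)$.
\end{defi}

\begin{prop}\label{prop:exist}
Let $g_i\to g$ be a locally uniformly convergent sequence of holomorphic maps of $\C^2$, and let $Y_0\subset\C^2$ be compact. For each $i$, let $\Phi^i:\Omega\to Y_0$ be holomorphic, and let $\zeta^i$ be a random point of $Q$ such that the forward $g_i$-orbit of $\Phi^i(\zeta^i)$ stays in $Y_0$. Suppose that, for some integers $m_i\to\infty$, the digits and the times \eqref{equ:n} associated with $g_i,\Phi^i,\zeta^i$ satisfy
$$\liminf_{i\to\infty}\frac{H(\xi_{[1,m_i]})}{m_i}\geq s\log2,\qquad
\limsup_{i\to\infty}\frac{\E\,n_{m_i}}{m_i}\leq\theta<\infty.$$
Then $g$ has a $k$-dimensional scenery with $\h\geq s\log2$ and $\bar\tau\leq\theta$.
\end{prop}

\begin{proof}
Fix a large $i$. For $1\leq j\leq m_i$ put $\phi_j=g_i^{n_j}\circ\Phi^i_j$ and $\tau_j=n_j-n_{j-1}$. If $n_j=0$ then $\phi_j(\Omega)\subset Y_0$. Otherwise $g_i^{n_j-1}(\Phi^i_j(\Omega))$ meets $Y_0$ and has diameter less than $1$. So $\phi_j\in\mathcal O(Y)$ for a ball $Y\supset Y_0$ that does not depend on $i$. For $j\notin[1,m_i]$, let $\tau_j=0$ and let $\phi_j$ be a fixed constant map. We keep the digits $\xi_j$ of $\zeta^i$ for all $j\geq1$ and put $\xi_j=0$ for $j\leq0$.

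Let $I$ be uniform on $\{1,\dots,m_i\}$ and independent of $\zeta^i$, and let $\P_i$ be the law of $(\omega_{I+j})_{j\in\Z}$. Under $\P_i$, each $\tau_j$ has mean at most $\E\,n_{m_i}/m_i$. Hence the sequence $\P_i$ is tight, and we may assume that it converges weakly to some $\P$. The measure $\P_i$ differs from its shift by at most $2/m_i$ in total variation, so $\P$ is stationary. By lower semicontinuity, $\bar\tau\leq\theta$.

By Skorokhod's theorem we may realize the convergence almost surely. Then each $\xi_j$ and each $\tau_j$ is eventually constant, each $\phi_j$ converges locally uniformly, and $\zeta_0$ converges in $Q$. Under $\P_i$, property (S3) holds with $g_i$ in place of $g$. For each fixed $j$, the same is true of (S1) with probability tending to $1$. Both pass to the limit. With probability tending to $1$ we also have
$$\diam g_i^{\tau_1}\big(\phi_0(S_{\xi_1}(\Omega))\big)\geq1.$$
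Since $S_{\xi_1}(\Omega)$ is compactly contained in $\Omega$, this inequality passes to the limit as well. It implies (S2).

It remains to bound the entropy. Let $\cP$ be a finite partition of the space of pasts $(\omega_j)_{j\leq0}$ whose atoms have $\P$-null boundaries. At stage $i$, the past is a function of $I$ and $\xi_{[1,I]}$. Conditioning on more information decreases entropy, so
$$H_{\P_i}(\xi_1\mid\cP)\geq\frac1{m_i}\sum_{j=1}^{m_i}H(\xi_{j+1}\mid\xi_{[1,j]})\geq\frac{H(\xi_{[1,m_i]})-\log\#\cD}{m_i}\,.$$
The left side converges to $H_\P(\xi_1\mid\cP)$, which is therefore at least $s\log2$. An increasing sequence of such partitions generates $\cF_0$, and martingale convergence gives $\h\geq s\log2$.
\end{proof}

\begin{lem}\label{lem:dec}
Let $\P=\int\P_e\,de$ be the ergodic decomposition of a scenery. Then almost every $\P_e$ is a scenery, $\bar\tau=\int\bar\tau_e\,de$ and $\h=\int\h_e\,de$.
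\end{lem}

\begin{proof}
Only the last identity needs comment. By the ergodic theorem applied in negative time, the component $e$ is $\cF_0$-measurable up to null sets. Hence the conditional laws of $\xi_1$ given $\cF_0$ under $\P$ and under $\P_e$ agree almost surely.
\end{proof}

\subsection{Entropy of scales versus entropy of iterates}

\begin{prop}\label{prop:entropy}
An ergodic $k$-dimensional scenery for $g$ has $\bar\tau>0$, and one of the following holds.
\begin{enumerate}
\item[\rm(i)] $\h\leq2(k-1)\log2$.
\item[\rm(ii)] There is an ergodic, compactly supported, $g$-invariant probability measure $\mu$ which has $\chi=(\log2)/\bar\tau$ among its Lyapunov exponents and satisfies
\begin{equation}\label{equ:key}
\h\leq2(k-1)\log2+\bar\tau\,h_\mu\,.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Put $N_j=\tau_1+\dots+\tau_j$. By (S1),
\begin{equation}\label{equ:iter}
\phi_j=g^{N_j}\circ\phi_0\circ S_{\xi_1}\circ\dots\circ S_{\xi_j}.
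\end{equation}
As $\zeta_{j-1}=S_{\xi_j}(\zeta_j)$, it follows that
\begin{equation}\label{equ:der}
z_j=g^{N_j}(z_0),\qquad D\phi_j(\zeta_j)=2^{-j}\,Dg^{N_j}(z_0)\,D\phi_0(\zeta_0).
\end{equation}
If $\bar\tau=0$, then all $N_j$ vanish and $\diam\phi_j(\Omega)\to0$ almost surely. This contradicts (S2) and stationarity. So $\bar\tau>0$, and $N_j/j\to\bar\tau$ almost surely.

Since $\phi_0$ and $\xi_{[1,j-1]}$ are $\cF_{j-1}$-measurable, the chain rule for entropy gives
\begin{equation}\label{equ:block}
H(\xi_{[1,l]}\mid\phi_0)\geq\sum_{j=1}^lH(\xi_j\mid\cF_{j-1})=l\,\h\qquad\text{for all }l\geq1.
\end{equation}

\medskip\noindent\emph{Step 1: the degenerate case.}
If a partial derivative $\partial_r\phi_0(\zeta_0)$ vanishes then, by \eqref{equ:der}, so does $\partial_r\phi_1(\zeta_1)$. By ergodicity, each of these events has probability $0$ or $1$.

Suppose that $D\phi_0(\zeta_0)=0$ almost surely. By (S2), $\zeta_0$ lies in the zero set $Z$ of a non-zero holomorphic function on $\Omega$ that depends only on $\phi_0$. The set $Z\cap Q$ meets at most $C(\phi_0)\,2^{2(k-1)l}$ closed dyadic cubes of side $2^{-l}$. For $k=1$ this holds because $Z\cap Q$ is finite. For $k=2$ it holds because $Z$ has locally finite area and, by Lelong's inequality, area at least $\pi\rho^2$ in each small ball of radius $\rho$ centred on $Z\cap Q$. Dominated convergence gives
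$$\limsup_{l\to\infty}\frac1lH(\xi_{[1,l]}\mid\phi_0)\leq2(k-1)\log2,$$
and (i) follows from \eqref{equ:block}.

From now on we may assume, after exchanging the coordinates if necessary, that $v:=\partial_1\phi_0(\zeta_0)\neq0$ almost surely.

\medskip\noindent\emph{Step 2: the invariant measure.}
Define
$$\mu=\frac1{\bar\tau}\,\E\sum_{0\leq n<\tau_1}\delta_{g^n(z_0)}\,.$$
By (S3), this is a probability measure on $Y$. Let $F$ be a bounded Borel function. Birkhoff's theorem for the scenery, together with $N_{j+1}/N_j\to1$, shows that almost surely
$$\frac1M\sum_{n<M}F(g^n(z_0))\longrightarrow\int F\,d\mu\qquad(M\to\infty).$$
Applying this to $F$ and $F\circ g$, we see that $\mu$ is invariant. Applying it to the indicator of an invariant set, we see that $\mu$ is ergodic.

The law of $z_0$ is absolutely continuous with respect to $\mu$. Indeed, if $\mu(A)=0$ then
$$\P(z_j\in A,\ \tau_{j+1}\geq1)\leq\bar\tau\,\mu(A)=0\qquad\text{for all }j,$$
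and $z_0=z_j$ for the first $j\geq0$ with $\tau_{j+1}\geq1$.

\medskip\noindent\emph{Step 3: the exponent.}
By Step~2 and Oseledets' theorem, $\frac1n\log\|Dg^n(z_0)v\|$ converges almost surely to a Lyapunov exponent of $\mu$. By \eqref{equ:der},
$$\log\|Dg^{N_j}(z_0)v\|=j\log2+\log\|\partial_1\phi_j(\zeta_j)\|.$$
The last term is a finite stationary process, so it is almost surely bounded along a subsequence. The exponent is therefore $(\log2)/\bar\tau$.

\medskip\noindent\emph{Step 4: one block of digits.}
Write $\zeta_0=(u,w)\in\C\times\C^{k-1}$, and split the digits accordingly as $\xi_j=(\xi'_j,\xi''_j)$. When $k=1$, $w$ and $\xi''_j$ are trivial. Since $v\neq0$, the map $\phi_0(\cdot,w)$ is not constant. So the equation $\phi_0(u,w)=z_0$ has finitely many solutions $u\in[0,1]^2$, and each of them has at most four binary expansions. Thus the conditional law of the whole sequence $(\xi'_j)_{j\geq1}$, given $\phi_0$, $(\xi''_j)_{j\geq1}$ and $z_0$, has finite support. By dominated convergence,
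$$H\big(\xi'_{[1,L]}\mid\phi_0,(\xi''_j)_{j\geq1},z_0\big)=o(L).$$
Moreover $H(N_L)\leq1+\log(1+L\bar\tau)=o(L)$, by the usual bound for the entropy of a non-negative integer variable with given mean.

Fix $\eps>0$, and choose $L$ so that both quantities are less than $\eps L$. By martingale convergence, there are an integer $L'\geq L$ and a finite Borel partition $\cQ$ of $\C^2$ such that
\begin{equation}\label{equ:one}
H\big(\xi'_{[1,L]}\mid\phi_0,\ \xi''_{[1,L']},\ \cQ(z_0)\big)<\eps L.
\end{equation}
Here $\cQ(z)$ is the atom containing $z$.

\medskip\noindent\emph{Step 5: many blocks.}
For $m\geq1$ consider
$$U_1=\xi''_{[1,\,mL+L']},\qquad U_2=(N_{rL})_{1\leq r\leq m},\qquad U_3=\big(\cQ(z_{rL})\big)_{0\leq r<m}\,.$$
By \eqref{equ:iter}, $\phi_{rL}$ is determined by $\phi_0$, $U_2$ and $\xi_{[1,rL]}$. We apply the chain rule block by block, and use \eqref{equ:one} and stationarity in each block. This gives
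$$H\big(\xi_{[1,mL]}\mid\phi_0,U_1,U_2,U_3\big)\leq m\eps L.$$
We also have $H(U_1)\leq2(k-1)(mL+L')\log2$ and $H(U_2)\leq mH(N_L)\leq m\eps L$.

To estimate $U_3$, let $M=\lceil mL(\bar\tau+\eps)\rceil$. Call an atom of $\bigvee_{n<M}g^{-n}\cQ$ \emph{large} if its $\mu$-measure is at least $e^{-M(h_\mu+\eps)}$. There are at most $e^{M(h_\mu+\eps)}$ large atoms. Let $A_m$ be the event that $z_0$ lies in a large atom and $N_{mL}<M$. By the Shannon-McMillan-Breiman theorem and the absolute continuity proved in Step~2, $\P(A_m)\to1$. On $A_m$, the variable $U_3$ is determined by $U_2$ and the atom of $z_0$, because $z_{rL}=g^{N_{rL}}(z_0)$. Hence
$$H(U_3\mid U_2)\leq\log2+M(h_\mu+\eps)+(1-\P(A_m))\,m\log\#\cQ.$$
By \eqref{equ:block}, the sum of these four bounds is at least $mL\,\h$. Dividing by $mL$ and letting $m\to\infty$,
$$\h\leq2(k-1)\log2+2\eps+(\bar\tau+\eps)(h_\mu+\eps).$$
The entropy $h_\mu$ is finite, since $g$ is Lipschitz on the support of $\mu$. Letting $\eps\to0$ proves \eqref{equ:key}.
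\end{proof}

\section{The upper bound}\label{sec:up}

\begin{prop}\label{prop:up}
Let $f_i\to f$ in $\cH$, and suppose that the maps $f_i$ have exponential escape with the same constants $R,C,\kappa$. Let $X_i=K^-(f_i)\cap B_R$. If
$$s:=\limsup_{i\to\infty}\UBD(X_i)>2,$$
then $f$ has an ergodic measure $\mu$ with $h_\mu>0$ and $h_\mu/|\lambda^-_\mu|\geq s-2$.
\end{prop}

\begin{proof}
We use Section~\ref{sec:stat} with $k=2$, $g_i=f_i^{-1}$ and $g=f^{-1}$. Let $\Phi$ be the composition of a dilation by $2R$ and a translation which maps $Q$ onto $[-R,R]^4\supset B_R$.

Pass to a subsequence along which $\UBD(X_i)\to s$. We can choose $m_i\to\infty$ so that the points of $\Phi^{-1}(X_i)$ have at least $2^{(s-o(1))m_i}$ different words $\xi_{[1,m_i]}$. Select one point for each word, and let $\zeta^i$ be uniformly distributed among the selected points. Then $H(\xi_{[1,m_i]})\geq(s-o(1))\,m_i\log2$. By Fact~\ref{fa:filt}, the $g_i$-orbit of $\Phi(\zeta^i)$ stays in $B_R$.

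Suppose that $n_{m_i}>n$. For $0\leq j\leq n$, the set $g_i^j(\Phi_{m_i}(\Omega))$ meets $B_R$ and has diameter less than $1$, so it lies in $B_{R+1}$. By \eqref{equ:esc},
$$(6R)^4\,2^{-4m_i}=\vol\big(\Phi_{m_i}(\Omega)\big)\leq Ce^{-\kappa n}.$$
Hence $n_{m_i}\leq(4\kappa^{-1}\log2)\,m_i+O(1)$, uniformly in $i$ and in the selected point.

Proposition~\ref{prop:exist} and Lemma~\ref{lem:dec} now provide an ergodic scenery for $g$ with $\h\geq s\log2$. As $s>2$, alternative (ii) of Proposition~\ref{prop:entropy} holds. It gives an ergodic measure $\mu$ and an exponent $\chi>0$ of $(g,\mu)$ with
$$h_\mu\geq(s-2)\,\frac{\log2}{\bar\tau}=(s-2)\,\chi>0.$$
The exponents of $g$ are $-\lambda^-_\mu$ and $-\lambda^+_\mu$. The second is negative by Fact~\ref{fa:ly}, so $\chi=|\lambda_\mu^-|$.
\end{proof}

\section{Horseshoes and the lower bound}\label{sec:low}

\begin{lem}\label{lem:lsc}
The supremum in \eqref{equ:t} is unchanged if it is restricted to measures supported on horseshoes. The function $t$ is lower semicontinuous on $\cH$.
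\end{lem}

\begin{proof}
Let $\mu$ be ergodic and $0<\eps<h_\mu$, and take $\Lambda$ and $n$ from Fact~\ref{fa:katok}. For $\tilde f$ close enough to $f$, the continuation $\tilde\Lambda$ of $\Lambda$ has the same topological entropy, and $\|D\tilde f^nv\|\geq e^{n(\lambda^-_\mu-2\eps)}$ for its unit stable vectors $v$. The measure of maximal entropy $\nu$ of $\tilde f|_{\tilde\Lambda}$ therefore satisfies
$$\frac{h_\nu}{|\lambda_\nu^-|}\geq\frac{h_\mu-\eps}{|\lambda^-_\mu|+2\eps}\,.$$
Both assertions follow.
\end{proof}

\begin{prop}\label{prop:low}
Every H\'enon map satisfies $\HD(K^-)\geq2+t(f)$.
\end{prop}

\begin{proof}
Let $\nu$ be an ergodic measure of positive entropy on a horseshoe $\Lambda$, and put $\delta=h_\nu/|\lambda^-_\nu|$. By Lemma~\ref{lem:lsc}, it suffices to show that $\HD(K^-)\geq2+\delta$.

By Fact~\ref{fa:ly}, some closed disk $\Delta$ in a stable manifold has $\HD(\Delta\cap\Lambda)\geq\delta$. By compactness, there is a point $z\in\Delta\cap\Lambda$ all of whose neighbourhoods in $\Delta\cap\Lambda$ have dimension at least $\delta$. Choose holomorphic coordinates $(u,w)$ near $z$ in which $\Delta\subset\{u=0\}$ and the local unstable manifold of $z$ is $\{w=0\}$.

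Local unstable manifolds vary continuously on $\Lambda$. So, after rescaling $u$, there is a set $E\subset\C$ with $\HD(E)\geq\delta$ and the following property. For each $e\in E$, the point $(0,e)$ is in $\Lambda$ and its unstable manifold contains a holomorphic graph
$$w=\gamma_e(u),\quad|u|<1,\qquad\text{with }\gamma_e(0)=e\text{ and }|\gamma_e|<\tfrac12.$$
These graphs lie in $K^-$. They are pairwise disjoint, since two of them that meet agree near the common point, and hence everywhere.

For $e\neq e'$, the function $-\log|\gamma_e-\gamma_{e'}|$ is positive and harmonic. By Harnack's inequality, for $|u|<\rho<1$,
$$|\gamma_e(u)-\gamma_{e'}(u)|\geq|e-e'|^{\frac{1+\rho}{1-\rho}}.$$
Thus every slice $\{u=\text{const}\}$ with $|u|<\rho$ meets $K^-$ in a set of dimension at least $\frac{1-\rho}{1+\rho}\,\delta$. Eilenberg's slicing inequality \cite[2.10.25]{Fe} gives $\HD(K^-)\geq2+\frac{1-\rho}{1+\rho}\,\delta$. Now let $\rho\to0$.
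\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:esc}]
By \eqref{equ:esc}, $X$ has zero volume. Hence so does the closed set $K^-$, and $J^-=K^-$. Fact~\ref{fa:mme} shows that $t(f)>0$, so by Proposition~\ref{prop:low},
$$\UBD(X)\geq\HD(X)\geq2+t(f)>2.$$
Proposition~\ref{prop:up}, applied to the constant sequence $f_i=f$, gives an ergodic measure $\mu$ with
$$\UBD(X)\leq2+\frac{h_\mu}{|\lambda^-_\mu|}\leq2+t(f).$$
So all these inequalities are equalities, and $\mu$ realizes the supremum. The lower box dimension lies between $\HD(X)$ and $\UBD(X)$, so the box dimension exists.

If $f_i\to f$ with fixed constants, Proposition~\ref{prop:up} gives $\limsup t(f_i)\leq t(f)$. Lemma~\ref{lem:lsc} gives $\liminf t(f_i)\geq t(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We have $\vol(f^n(B_{R+1}))=\beta^{2n}\,\vol(B_{R+1})$. So every dissipative map has exponential escape, with constants that are locally uniform in $\cH$. Apply Theorem~\ref{theo:esc}.
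\end{proof}

\section{Unfolding the logistic family}\label{sec:asym}

The map $T_{a,0}$ sends $\C^2$ into the line $\{y=0\}$, on which it acts as $p_a$. Its compactly supported ergodic measures are those of $p_a$, and their exponents are $\int\log|p_a'|\,d\mu$ and $-\infty$.

\begin{fact}[\cite{Ly,Pr1}]\label{fa:brolin}
The compactly supported invariant probability measures of $p_a$ have entropy at most $\log2$. Equality holds for exactly one of them, and its Lyapunov exponent is $\chi(a):=\log2+\frac12G_\M(a)$.
\end{fact}

\begin{prop}\label{prop:deg}
Let $(a_i,b_i)\to(a_0,0)$ with $b_i\neq0$, and let $\mu_i$ be ergodic measures of $T_{a_i,b_i}$ with $h_{\mu_i}\to\log2$. Then $\lambda^+_{\mu_i}\to\chi(a_0)$.
\end{prop}

\begin{proof}
Put $g_i=T_{a_i,b_i}$ and $g=T_{a_0,0}$. We may assume that $|b_i|\leq1$ and $h_{\mu_i}>0$. Along a bounded two-sided orbit we have $x_{n+1}=x_n^2+a_i+b_ix_{n-1}$, so $\rho=\sup|x_n|$ satisfies $\rho^2\leq2\rho+|a_i|$. Thus all the measures $\mu_i$ live in one compact set, and the exponents $\lambda_i:=\lambda^+_{\mu_i}$ are bounded above. Also $\lambda_i\geq h_{\mu_i}/2$. It is therefore enough to show that, if $\lambda_i\to\lambda\in(0,\infty)$, then $\lambda=\chi(a_0)$.

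We use Section~\ref{sec:stat} with $k=1$. Fix a large $i$ and a typical unstable manifold of $\mu_i$. Choose a holomorphic embedding $\Phi^i$ of $\Omega$ into it, with image of diameter at most $1$, so that $\Phi^i(Q)$ has positive conditional measure. The tangent vectors of this manifold grow at rate $\lambda_i$ at almost every point. So there are $c_i>0$ and a set of positive conditional measure, whose points $\Phi^i(\zeta)$, $\zeta\in Q$, lie in the support of $\mu_i$ and satisfy
\begin{equation}\label{equ:grow}
\|(g_i^n\circ\Phi^i)'(\zeta)\|\geq c_i\,e^{n(\lambda_i-1/i)}\qquad\text{for all }n\geq0.
\end{equation}
Let $\zeta^i$ be distributed according to the normalized restriction of the conditional measure to this set. By Fact~\ref{fa:ly}, its law has lower pointwise dimension at least $h_{\mu_i}/\lambda_i$ almost everywhere. Fatou's lemma gives
$$\liminf_{m\to\infty}\frac1mH(\xi_{[1,m]})\geq\frac{h_{\mu_i}}{\lambda_i}\,\log2.$$
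If $n<n_m$, then $g_i^n(\Phi^i_m(\Omega))$ has diameter less than $1$. The distance from $Q$ to $\partial\Omega$ is $1$, so Cauchy's estimate gives $2^{-m}\|(g_i^n\circ\Phi^i)'(\zeta^i)\|\leq1$. Together with \eqref{equ:grow}, this yields
$$n_m\leq1+\frac{m\log2+|\log c_i|}{\lambda_i-1/i}\,.$$

If $m_i$ grows fast enough, the hypotheses of Proposition~\ref{prop:exist} therefore hold with $s=\theta=(\log2)/\lambda$. We obtain a one-dimensional scenery for $g$ with $\h\geq\theta\log2$ and $\bar\tau\leq\theta$.

Consider an ergodic component $\P_e$. By Proposition~\ref{prop:entropy} and Fact~\ref{fa:brolin}, $\h_e\leq\bar\tau_e\log2$. As $\bar\tau_e>0$, equality is possible only in alternative (ii) with $h_\mu=\log2$, and then $\bar\tau_e=(\log2)/\chi(a_0)$. By Lemma~\ref{lem:dec},
$$\theta\log2\leq\int\h_e\,de\leq\log2\int\bar\tau_e\,de\leq\theta\log2.$$
So equality holds for almost every $e$, and $\theta=\int\bar\tau_e\,de=(\log2)/\chi(a_0)$. That is, $\lambda=\chi(a_0)$.
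\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:asym}]
Put $\ell=\log(1/|b|)$ and $t=t(T_{a,b})$. Let $\mu$ realize the supremum in \eqref{equ:t}, as allowed by Theorem~\ref{theo:main}, and let $\nu$ be an ergodic measure of entropy $\log2$. Since $|\lambda^-|=\ell+\lambda^+$ for both measures,
\begin{equation}\label{equ:sand}
\frac{\log2}{\ell+\lambda^+_\nu}\;\leq\;t=\frac{h_\mu}{\ell+\lambda^+_\mu}\;\leq\;\frac{\log2}{\ell+\lambda^+_\mu}\,.
\end{equation}
As $(a,b)\to(a_0,0)$, we have $\ell\to\infty$, while $\lambda^+_\mu$ and $\lambda^+_\nu$ remain positive and bounded. The first inequality forces $h_\mu\to\log2$. By Proposition~\ref{prop:deg}, both exponents converge to $\chi(a_0)$. Now \eqref{equ:sand} gives
$$\frac{\log2}{t}=\ell+\chi(a_0)+o(1)=\log\frac2{|b|}+\frac12G_\M(a_0)+o(1).$$
The theorem follows from $\HD(J^-_{a,b})=2+t$ and $G_\M(-2)=0$.
\end{proof}

\begin{thebibliography}{99}
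\small
\bibitem{ACW} A.~Avila, S.~Crovisier, A.~Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021), 107496.
\bibitem{AL} A.~Avila, M.~Lyubich, Lebesgue measure of Feigenbaum Julia sets, \emph{Ann. of Math.} 195 (2022), 1--88.
\bibitem{BLS} E.~Bedford, M.~Lyubich, J.~Smillie, Polynomial diffeomorphisms of $\C^2$ IV, \emph{Invent. Math.} 112 (1993), 77--125.
\bibitem{BS1} E.~Bedford, J.~Smillie, Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity, \emph{Invent. Math.} 103 (1991), 69--99.
\bibitem{BS2} E.~Bedford, J.~Smillie, Polynomial diffeomorphisms of $\C^2$ II, \emph{J. Amer. Math. Soc.} 4 (1991), 657--679.
\bibitem{BS8} E.~Bedford, J.~Smillie, Polynomial diffeomorphisms of $\C^2$ VIII: quasi-expansion, \emph{Amer. J. Math.} 124 (2002), 221--271.
\bibitem{BFU} T.~Bedford, A.~Fisher, M.~Urba\'nski, The scenery flow for hyperbolic Julia sets, \emph{Proc. London Math. Soc.} 85 (2002), 467--492.
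\bibitem{Bu} D.~Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, arXiv:2111.06651.
\bibitem{BLT} D.~Burguet, G.~Liao, Y.~Tong, Entropic continuity of Lyapunov exponents in arbitrary dimension, arXiv:2611.34165.
\bibitem{BCS} J.~Buzzi, S.~Crovisier, O.~Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, \emph{Invent. Math.} 230 (2022), 767--849.
\bibitem{DGM} N.~Dobbs, J.~Graczyk, N.~Mihalache, Hausdorff dimension of Julia sets in the logistic family, \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{DGM2} N.~Dobbs, J.~Graczyk, N.~Mihalache, Precise asymptotics at the tip of the Mandelbrot set, arXiv:2607.29326.
\bibitem{Du} R.~Dujardin, Continuity of Lyapunov exponents for polynomial automorphisms of $\C^2$, \emph{Ergodic Theory Dynam. Systems} 27 (2007), 1111--1133.
\bibitem{Fe} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FS} J.~E.~Forn\ae ss, N.~Sibony, Complex H\'enon mappings in $\C^2$ and Fatou-Bieberbach domains, \emph{Duke Math. J.} 65 (1992), 345--380.
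\bibitem{FM} S.~Friedland, J.~Milnor, Dynamical properties of plane polynomial automorphisms, \emph{Ergodic Theory Dynam. Systems} 9 (1989), 67--99.
\bibitem{Fu} H.~Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 405--422.
\bibitem{GS} J.~Graczyk, S.~Smirnov, Non-uniform hyperbolicity in complex dynamics, \emph{Invent. Math.} 175 (2009), 335--415.
\bibitem{HS} M.~Hochman, P.~Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.
\bibitem{Ka} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.
\bibitem{LY} F.~Ledrappier, L.-S.~Young, The metric entropy of diffeomorphisms II, \emph{Ann. of Math.} 122 (1985), 540--574.
\bibitem{Ly} M.~Lyubich, Entropy properties of rational endomorphisms of the Riemann sphere, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 351--385.
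\bibitem{MM} H.~McCluskey, A.~Manning, Hausdorff dimension for horseshoes, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 251--260.
\bibitem{Pr1} F.~Przytycki, Hausdorff dimension of harmonic measure on the boundary of an attractive basin for a holomorphic map, \emph{Invent. Math.} 80 (1985), 161--179.
\bibitem{Pr2} F.~Przytycki, Iterations of holomorphic Collet-Eckmann maps: conformal and invariant measures, \emph{Trans. Amer. Math. Soc.} 350 (1998), 717--742.
\bibitem{Ru} D.~Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Bras. Mat.} 9 (1978), 83--87.
\bibitem{Sh} M.~Shishikura, The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets, \emph{Ann. of Math.} 147 (1998), 225--267.
\bibitem{VW} A.~Verjovsky, H.~Wu, Hausdorff dimension of Julia sets of complex H\'enon mappings, \emph{Ergodic Theory Dynam. Systems} 16 (1996), 849--861.
\bibitem{W1} C.~Wolf, Dimension of Julia sets of polynomial automorphisms of $\C^2$, \emph{Michigan Math. J.} 47 (2000), 585--600.
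\bibitem{W2} C.~Wolf, Hausdorff and topological dimension for polynomial automorphisms of $\C^2$, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1313--1327.
\end{thebibliography}

\end{document}
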